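\documentclass{article}
\usepackage{amsmath,amssymb,a4}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\RP}{\overline{\mathbb R}}
\newcommand{\G}{\Gamma}
\newcommand{\Lap}{\boldsymbol{\Delta}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CX}{\mathcal X}
\newcommand{\CH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}{\operatorname{Gen}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb R)}
\newcommand{\qed}{\hfill$\square$}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\begin{document}
\title{The Laplacian on metric trees with independent edge lengths:
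absence of localization at every disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The spectral type of the Laplacian on an infinite metric tree is very
sensitive to the lengths of the edges. On a homogeneous tree there are bands
of absolutely continuous spectrum. If one random length is chosen for each
generation, the tree remains regular, the problem reduces to the half-line,
and the bands give way to Anderson localization; see \cite{S}, Theorem 5.8 and
the discussion following it.

Suppose now that every edge receives its own length, independently of the
others. Then there is no reduction to the half-line. It is known that
absolutely continuous spectrum survives when the lengths are close to a
constant. By analogy with the Anderson model on a tree, one might expect
localized states to appear when the disorder is strong.

We show that this never happens. {\sl If the common distribution of the
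lengths has no atoms, then almost surely the entire spectrum of the Laplacian
is purely absolutely continuous.} The distribution is otherwise arbitrary: it
may be singular, and it need not have any moments. The branching numbers may
be random too. The spectrum is found explicitly. For distributions with atoms,
the Bernoulli distribution for instance, we prove that the absolutely
continuous spectrum fills the whole spectrum, apart from an explicit sequence
of eigenvalues.

The reason is an elementary property of the Kirchhoff conditions. The
amplitude $(\psi^2+k^{-2}\psi'^2)^{1/2}$ of a real solution of
$-\psi''=k^2\psi$ is constant on each edge, and the amplitude entering a
vertex is at most the sum of the amplitudes leaving it. So, at any energy, the
sum of the amplitudes over a generation cannot decay. Together with
independence, this produces more resonances than a real-valued Weyl function
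can sustain. To make the argument work for every distribution, we prove that
any real solution of the recursion for the Weyl function has a density, at all
the relevant energies.

\bigskip

We describe the earlier work closest to ours. The spectrum of the homogeneous
tree was studied in \cite{C} and computed in \cite{SS}. Localization for
lengths depending only on the generation was proved in \cite{HP} and, for
singular distributions as well, in \cite{DFS}.
\vskip0.2cm
The model with independent lengths was treated by Aizenman, Sims and Warzel
\cite{ASW}. They proved that the absolutely continuous spectrum is continuous
in measure as the disorder tends to zero. Anantharaman, Ingremeau, Sabri and
Winn \cite{AISW} obtained purely absolutely continuous spectrum on compact
intervals inside the unperturbed bands, for a wide class of trees. Both papers
require weak disorder, and we know of no result on the spectral type of this
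model without that assumption.
\vskip0.2cm
The discrete Anderson model on a tree has extended states at weak disorder
\cite{Kl,FHS} and is localized at strong disorder \cite{AM}; for the mobility
edge see \cite{AL}. Aizenman and Warzel \cite{AW} discovered that growth of
the $\ell^1$-norm of the Green function over spheres forces absolutely
continuous spectrum. We owe this mechanism of resonant delocalization to them.
Their theorem concerns random potentials with a regular density, and we do not
use it. Subsections 6.3 and 6.4 give a direct argument for our setting.
\vskip0.2cm
For discrete trees with random branching, absolutely continuous spectrum was
obtained in \cite{Ke,AB} when the branching numbers fluctuate little. Trees
with leaves, which we exclude, can behave differently: by \cite{BO}, the
adjacency operator of a supercritical percolation cluster may have no
absolutely continuous spectrum.

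\bigskip

Sections 2 -- 4 introduce the trees, the operator and the Weyl functions. The
results are stated in Sect.~5 and proved in Sect.~6. Sect.~7 treats trees
without boundary and gives an application to the simple random walk.

\section{Random rooted trees}
\subsection{Geometry of the tree}
Let $l>0$ be a random variable, and let $\CL$ be the support of its
distribution in $(0,\infty)$. Let $B$ be an integer-valued random variable,
independent of $l$, with
\[
B\ge2,\qquad K:=\E B<\infty .
\]
The least value which $B$ takes with positive probability is denoted by $b$.
The basic example is $B\equiv b$.

The edges of the tree $\G$ are labelled by words. A single edge $\varnothing$
starts at the root $o$. An edge $e$ has length $l_e$, and its {\sl successors}
$e1,\dots,eB_e$ start at its endpoint. The pairs $(l_e,B_e)$ are independent
copies of $(l,B)$. We write $\gen(e)$ for the length of the word $e$, and
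$\G_e$ for the subtree formed by $e$ and its descendants. The words in the
letters $1,2$ are always present. We call them {\sl binary} edges.

Choose $a>0$ with $K\E e^{-al}<1$. The expected number of edges starting
within distance $R$ of $o$ is at most $e^{aR}\sum_n(K\E e^{-al})^n$. So,
almost surely, every ball meets only finitely many edges, and all $l_e$ belong
to $\CL$. We consider only such realizations.

\subsection{Homogeneous trees}
Put
\begin{equation}\label{theta}
\theta_b=\arccos\frac{2}{b^{1/2}+b^{-1/2}}
=\arctan b^{1/2}-\arctan b^{-1/2}
=\max_{x>0}\,(\arctan bx-\arctan x).
\end{equation}
If $B\equiv b$ and $l\equiv L$, the spectrum of the Laplacian consists of the
bands $\{k^2: kL\in[\theta_b,\pi-\theta_b]+\pi\Z\}$ and the eigenvalues
$(\pi n/L)^2$, $n\ge1$; see \cite{SS} or \cite{S}, Theorem 5.7.

\section{The Laplace operator}
We use the definitions of \cite{S}. The space $\mathsf H^1(\G)$ consists of
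the continuous functions $f$, absolutely continuous on the edges, with
$f,f'\in\mathsf L^2(\G)$. Its subspace $\mathsf H^{1,0}(\G)$ is defined by
$f(o)=0$. Functions of bounded support are dense in both. The operator $-\Lap$
corresponds to the form $\int_\G|f'|^2$ on $\mathsf H^{1,0}(\G)$. This gives
the Dirichlet condition at $o$ and the Kirchhoff conditions at the other
vertices.

Let $G_y(z)$ be the diagonal value of the kernel of $(-\Lap-z)^{-1}$ at an
interior point $y$ of an edge. Then $G_y(z)=\int(\lambda-z)^{-1}d\rho_y(\lambda)$,
where $(1+\lambda)^{-2}\rho_y$ is the spectral measure of the vector
$(-\Lap+1)^{-1}\delta_y$. When $y$ runs over a countable dense set, these
vectors span a dense subspace. So the spectrum is purely absolutely continuous
if all the corresponding measures $\rho_y$ are absolutely continuous. Recall
that the absolutely continuous part of $\rho_y$ has the density
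$\pi^{-1}\im G_y(\lambda+i0)$, and that the singular part is carried by the
set where $\im G_y(\lambda+i0)=\infty$.

\section{The basic recursion}
The material of this section is standard, cf.\ \cite{ASW}. Let $k$ belong to
the open upper half-plane $\C_+$. On $\G_e$ there is a unique solution
$\psi\in\mathsf H^1(\G_e)$ of $-\psi''=k^2\psi$ which satisfies the Kirchhoff
conditions and equals $1$ at the initial point of $e$. Taking the derivative
at that point, we define the {\sl Weyl function}
\[
m_e(k)=k^{-1}\psi'(0)=k\|\psi\|^2-k^{-1}\|\psi'\|^2 .
\]
It is analytic and takes values in $\C_+$. Its distribution is denoted by
$\nu_k$. Solving the equation on $e$ gives
\begin{equation}\label{rec}
m_e=M_{kl_e}(s_e),\qquad s_e:=\sum_{j=1}^{B_e}m_{ej},\qquad
M_\theta(x):=\frac{\sin\theta+x\cos\theta}{\cos\theta-x\sin\theta}.
\end{equation}
For real arguments $M_\theta(x)=\tan(\theta+\arctan x)$. If $\sin\theta\ne0$,
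then
\begin{equation}\label{pole}
M_\theta(x)=-\cot\theta+\frac1{\sin^2\theta\,(\cot\theta-x)} .
\end{equation}

In the variable $w=(1+ix)/(1-ix)$ the map $M_\theta$ is multiplication by
$e^{2i\theta}$. For $x\in\C_+$ put
\[
Y(x)=\frac{\im x}{1+|x|^2}=\frac{1-|w|^2}{2(1+|w|^2)},\qquad Z(x)=\frac1{Y(x)} .
\]
For $x,h\in\C_+$ and $\im\theta\ge0$ we have
\begin{equation}\label{Y}
Y(M_\theta x)\ge Y(x),\qquad Y(x+h)\ge\frac{1+|x|^2}{1+|x+h|^2}\,Y(x).
\end{equation}
The triangle and Cauchy--Schwarz inequalities give $Z(x+h)\le Z(x)+Z(h)$.
Hence
\begin{equation}\label{Z}
Z(m_e)\le Z(s_e)\le\sum_jZ(m_{ej}).
\end{equation}

An interior point $y$ of $e$ cuts $\G$ into two parts. Their Weyl functions
$m_\pm$ lie in $\C_+$, and $m_+=M_{kt}(s_e)$, where $t$ is the distance from
$y$ to the endpoint of $e$. We have
\begin{equation}\label{green}
G_y(k^2)=-\frac1{k(m_++m_-)},\qquad
|G_y(k^2)|\le\frac1{|k|\im m_+}\le\frac1{|k|}\sum_jZ(m_{ej}).
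\end{equation}

For a successor $f$ of $e$ put $h_f=s_e-m_f$ and $\omega_f=(l_e,B_e,h_f)$.
When the $m_e$ have distribution $\nu$, let $Q_\nu$ be the measure
$Q_\nu(A)=\E[B_\varnothing;\ \omega_1\in A]$. Its mass is $K$. Let
$e_1,\dots,e_n=e$ be the edges of generations $1,\dots,n$ leading to $e$.
Since disjoint subtrees are independent, for every $F\ge0$
\begin{equation}\label{many}
\E\sum_{\gen(e)=n}F(\omega_{e_1},\dots,\omega_{e_n},m_e)
=\int F\,dQ_\nu^{\otimes n}\,d\nu .
\end{equation}

\section{Main results}
\subsection{The spectrum and its type}
Introduce the sets
\begin{gather*}
\CG_\pm=\{k>0:\ \pm k\CL\subset[0,\theta_b]+\pi\Z\},\qquad
\CA=(0,\infty)\setminus(\CG_+\cup\CG_-),\\
\Sigma=\overline{\{k^2:k\in\CA\}} .
\end{gather*}
The sets $\CG_\pm$ are closed in $(0,\infty)$. The set $\CA$ is open, and it
contains all $k$ such that $kL\in\pi/2+\pi\Z$ for some $L\in\CL$.

\begin{theo}\label{pure}
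Suppose that the distribution of $l$ has no atoms. Then almost surely the
spectrum of $-\Lap$ is purely absolutely continuous and coincides with
$\Sigma$.
\end{theo}

If $\CL$ is unbounded, then $\Sigma=[0,\infty)$. If $\CL=[L_1,L_2]$ with
$L_1<L_2$, then $\Sigma$ is the union over $L\in\CL$ of the spectra described
in Subsection 2.2. In this case $\Sigma$ starts at $(\theta_b/L_2)^2$ and has
no gaps above $\theta_b^2/(L_2-L_1)^2$.

The next theorem needs no assumption on $l$.

\begin{theo}\label{all}
For almost every $k\in\CA$, the limit of $m_\varnothing(\sqrt{k^2+i\eta})$ as
$\eta\downarrow0$ almost surely exists and belongs to $\C_+$. Almost surely
\[
\sigma_{\rm ac}(-\Lap)=\Sigma,\qquad
\sigma(-\Lap)=\Sigma\cup\{k^2:\ k>0,\ k\CL\subset\pi\Z\},
\]
and the points of the last set are eigenvalues.
\end{theo}

So Theorem \ref{pure} does not extend to all distributions. When $l$ has
atoms, we do not determine the singular spectrum embedded in $\Sigma$.

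\subsection{Limits of the Weyl function}
Both theorems rest on the following statement about a single energy.

\begin{theo}\label{key}
Let $k\in\CA$ and $\PP(\sin kl=0)=0$. Suppose that $k_i\in\C_+$, $k_i\to k$,
and that $\nu_{k_i}$ converge weakly on the Riemann sphere to a measure $\nu$
with $\nu(\{\infty\})=0$. Then $\nu(\C_+)=1$.
\end{theo}

\section{Proofs}
\subsection{Real solutions of the recursion}
In Subsections 6.1 -- 6.3 we fix $k\in\CA$ with $\PP(\sin kl=0)=0$. We assume
that $\nu$ is a probability measure on $\R$ which solves the recursion. This
means that $M_{kl}(m_1+\dots+m_B)$ has distribution $\nu$ when the $m_j$ have
distribution $\nu$ and are independent of each other and of $(l,B)$. By
Kolmogorov's extension theorem there are real random variables $m_e$ with
distribution $\nu$ which satisfy \eqref{rec}, such that disjoint subtrees
carry independent copies of the whole family. Formula \eqref{many} remains
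valid. We write $m=m_\varnothing$.

A point $x\in\RP=\R\cup\{\infty\}$ is identified with the line of slope $x$ in
$\R^2$, and $u_x$ is a unit vector on this line. The group $\SL$ acts on
$\RP$. For the metric $d(x,x')=|u_x\wedge u_{x'}|$ we have
\begin{equation}\label{dist}
d(Tx,Tx')=\frac{d(x,x')}{\|Tu_x\|\,\|Tu_{x'}\|}.
\end{equation}
Let $U(\theta)$ be the rotation by $\theta$, and let $S(h)$ be the unipotent
matrix acting as $x\mapsto x+h$. For a successor $f$ of $e$ put
$T_f=U(kl_e)S(h_f)$. Then
\begin{equation}\label{T}
m_e=T_fm_f,\qquad \|T_fu_{m_f}\|^2=\frac{1+s_e^2}{1+m_f^2}.
\end{equation}
Let $\mu_1$ be the distribution of $T_1$, and let $\mu$ be the image of
$Q_\nu$ under $(l,B,h)\mapsto U(kl)S(h)$. These two measures have the same
support. A matrix is {\sl elliptic} if its trace lies in $(-2,2)$.

\begin{lemma}\label{ell}
The measure $\nu$ has no atoms, and $\supp\mu$ contains a matrix $T$ such that
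$T^6$ is elliptic.
\end{lemma}
{\bf Proof.} Let $\CX$ be the support of $\nu$ in $\R$. The support of $\mu$
contains the matrices $U(\theta)S(h)$, where $\theta\in k\CL$ and $h$ is a sum
of $b-1$ points of $\CX$. Suppose that none of them is elliptic. We reduce the
angles $\theta$ modulo $\pi$ to $[-\pi/2,\pi/2]$.

Consider such an angle $\theta\in(0,\pi/2]$, and put $\alpha=\cos\theta$,
$\beta=\sin\theta$. The trace of $U(\theta)S(h)$ is $2\alpha-\beta h$. So the
sums $h$ avoid the interval $W=\{h:|2\alpha-\beta h|<2\}$, which contains $0$
and has length $4/\beta$. In particular $0\notin\CX$. The progression
$jx'+(b-1-j)x$, $0\le j\le b-1$, shows that
\begin{equation}\label{gap}
x'-x\ge4/\beta\qquad\text{whenever } x<0<x',\quad x,x'\in\CX.
\end{equation}
Put
\[
f(x)=M_\theta(bx)=-\frac\alpha\beta+\frac1{\beta(\alpha-\beta bx)} .
\]
For $x\in\CX$ we have $(b-1)x\notin W$, hence $bx\notin W$ and
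$|\alpha-\beta bx|\ge1$. Thus $f(\CX)$ is a subset of $\CX$ lying in an
interval of length $2/\beta$. By \eqref{gap} its points have a common sign.
This sign is negative, because $f(x)<0$ for every positive $x\in\CX$. On
$(-\infty,0)$ the function $f$ is continuous and increasing. So the orbit of a
point of $f(\CX)$ converges monotonically to a fixed point $x\in\CX$, and
$-1/\beta<x<0$. The equation $f(x)=x$ gives $\theta=\arctan b|x|-\arctan|x|$.
By \eqref{theta}, $\theta\le\theta_b$.

Symmetrically, an angle $\theta'\in[-\pi/2,0)$ satisfies
$\theta'\ge-\theta_b$ and yields a point of $\CX$ in $(0,1/|\sin\theta'|)$.
Angles of both signs cannot occur, since this would contradict \eqref{gap},
or its counterpart, for the angle of smaller modulus. Hence
$k\in\CG_+\cup\CG_-$, contrary to the assumption.

So one of our matrices is elliptic. Then $\CX$ is not a single point, since
all of them would fix that point. Suppose that $\nu$ has atoms, and let $F$ be
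the finite set of atoms of largest mass. For $x\in F$,
\[
\nu(\{x\})=\E\,\nu\bigl(\{M_{kl}^{-1}(x)-m_2-\dots-m_B\}\bigr).
\]
So the point on the right almost surely belongs to $F$. Fixing all the
variables except $m_2$, we see that $\CX$ is finite. But $M_\theta$ maps the
set of sums of $b$ points of $\CX$ injectively into $\CX$, for almost every
value $\theta$ of $kl$. This is impossible when $1<\#\CX<\infty$.

Thus $\nu$ has no atoms, and $\CX$ has no isolated points. Varying $h$
slightly, we obtain infinitely many traces in $(-2,2)$. For all but finitely
many of them the sixth power is elliptic. \qed

\subsection{Real solutions have a density}
\begin{prop}\label{ac}
The measure $\nu$ is absolutely continuous.
\end{prop}
This is obvious if $l$ has a density. In general the regularity has to come
from the branching. The proof takes four steps. The use of entropy in Step 2
follows an idea of Hochman \cite{Ho}, and Step 4 is the classical
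$\mathsf L^2$ argument for oscillatory integrals.

\vskip0.2cm
{\bf 1.} {\sl The measure fluctuates on every small scale.} A {\sl splitting}
is a symmetric measure on $\R^2$ whose marginal is at most $\nu$. Adding mass
on the diagonal, we can complete it to the distribution of an exchangeable
pair with marginals $\nu$. We claim that there are $L,R_0$ such that for every
small $r>0$ there is a splitting of mass $1/64$ carried by
\begin{equation}\label{split}
\{(x,x')\in[-R_0,R_0]^2:\ r\le|x-x'|\le Lr\}.
\end{equation}

We use Furstenberg's theorem in the following form, which needs no moment
condition (\cite{BL}, Part A, Ch.~III, Sect.~3). Let $g_n$ be independent,
identically distributed matrices in $\SL$. Suppose that the closed group
generated by their support is non-compact and leaves no non-empty finite
subset of $\RP$ invariant. Then $\|g_n\cdots g_1u_n\|\to\infty$ almost surely,
for each convergent sequence of unit vectors $u_n$.

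The group generated by $\supp\mu_1$ contains $S(h-h')$ for some $h\ne h'$, and
it does not fix $\infty$. So the theorem applies. By \eqref{dist}, there are
$n\ge1$ and $\Lambda$ such that for all $x\ne x'$
\begin{equation}\label{contr}
\mu_1^{*n}\bigl\{T:\ \Lambda^{-2}d(x,x')\le d(Tx,Tx')\le d(x,x')/4\bigr\}\ge3/4 .
\end{equation}

Suppose that we have a splitting of mass $1/8$ carried by $\{r\le d\le D\}$.
Place independent copies of its completed pair on two binary edges $e,e'$ of
generation $n$. On the other edges of this generation place independent pairs
$(x,x)$, where $x$ has distribution $\nu$. Apply \eqref{rec} to both
coordinates, with the same lengths and branching numbers. At the root we get
an exchangeable pair with marginals $\nu$.

Given the pair on $e$, the product of the matrices along the path to $e$,
computed from the first coordinates, has distribution $\mu_1^{*n}$. So with
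conditional probability at least $3/4-1/8$ the event in \eqref{contr} occurs
and the pair on $e'$ is diagonal. The same holds with $e$ and $e'$
interchanged. We obtain a splitting of mass at least
$2\cdot\frac18\cdot\frac58=\frac18+\frac1{32}$ on
$\{\Lambda^{-2}r\le d\le D/4\}$. Either it has mass at least $1/32$ on
$\{\Lambda^{-2}r\le d<r\}$, or we can repeat the construction with $D/4$ in
place of $D$.

For small $r$ we can start from a part of $\nu\otimes\nu$, with $D=1$, since
$\nu$ has no atoms. The process must stop, so the first alternative eventually
occurs. Choose $R_0$ with $\nu\{|x|>R_0\}\le1/128$. On $[-R_0,R_0]$ the metric
$d$ is comparable with the Euclidean one, and the claim follows.

\vskip0.2cm
{\bf 2.} {\sl The entropy is nearly maximal.} For a bounded random variable
$X$ and an integer $t\ge0$, let $H_t(X)$ be the Shannon entropy, to base 2, of
$\lfloor2^tX\rfloor$. Put $\CH(t)=H_t(\arctan m)$. We show that
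$\CH(t)/t\to1$.

Given $\eps>0$, choose $R\ge R_0$ such that $|m|>R$ and
$|m_3+\dots+m_B|>R$ each have probability at most $\eps$. Let
$X,X_1,X_2,\dots$ be independent, with the distribution $\nu$ conditioned on
$[-R,R]$. Below $C$ does not depend on $t$. Conditioning on the event
$|m|\le R$ gives
\[
(1-\eps)H_t(X)-C\le\CH(t)\le H_t(X)+\eps t+C .
\]
Next, $\arctan m\equiv kl+\arctan(m_1+\dots+m_B)$ modulo $\pi$. Conditioning
on $l,B$, $m_3,\dots,m_B$ and on the event $|m_1|,|m_2|\le R$, we get
$\CH(t)\ge(1-3\eps)H_t(X_1+X_2)-C$. Consequently
\[
H_t(X_1+X_2)\le H_t(X)+4\eps t+C .
\]
The entropy of a sum of $N$ independent copies of a discrete random variable
is a concave function of $N$ \cite{KV}. Applying this to
$\lfloor2^tX_i\rfloor$, we obtain for $V=X_1+\dots+X_N$
\begin{equation}\label{KV}
H_t(V)\le H_t(X)+4N\eps t+C .
\end{equation}

We estimate $H_t(V)$ from below. Take $N=4^j$ and $r=2^{-t-j}$, with $t$
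large. The splitting \eqref{split} can be completed to an exchangeable pair
whose marginals are distributed as $X$. Take $N$ independent such pairs
$(X_i,X_i')$ and condition on the unordered pairs. Then
$V=\text{const}+\frac12\sum\pm d_i$ with independent symmetric signs, where
$d_i=0$ or $r\le d_i\le Lr$.

With probability $1-O(1/N)$ at least $N/128$ of the $d_i$ are non-zero. In
that case the Erd\H os--Littlewood--Offord inequality \cite{Er} says that each
half-open interval of length $r$ has conditional probability $O(N^{-1/2})$. So
the mean conditional entropy of $\lfloor2^{t+j}V\rfloor$ is at least $j-O(1)$.
The conditional variance of $2^tV$ is at most $L^2$. So the conditional
entropy of $\lfloor2^tV\rfloor$ is bounded in terms of $L$.

The difference $H_{t+j}(V)-H_t(V)$ is the entropy of $\lfloor2^{t+j}V\rfloor$
given $\lfloor2^tV\rfloor$, and further conditioning can only decrease it.
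Hence it is at least $j-C_0$, where $C_0$ depends only on $L$. Summing over
the scales and using \eqref{KV}, we get
\[
\liminf_{t\to\infty}\CH(t)/t\ge(1-\eps)(1-C_0/j-4^{j+1}\eps).
\]
Letting $\eps\to0$ and then $j\to\infty$, we obtain $\CH(t)/t\to1$.

If $F$ is a union of at most $2^{0.9t}$ balls of radius $2^{1-t}$ in the
metric $d$, then $\CH(t)\le t-0.1\,t\,\nu(F)+C$. Therefore, as $r\to0$,
\begin{equation}\label{thin}
\sup\{\nu(F):\ F\text{ is a union of at most }r^{-0.9}
\text{ balls of radius }r\}\to0 .
\end{equation}

\vskip0.2cm
{\bf 3.} {\sl A Frostman estimate.} We show that there is a non-zero measure
$\nu_0\le\nu$ with
\begin{equation}\label{frost}
\nu_0(I)\le C|I|^{0.8}\qquad\text{for all intervals }I\subset\R .
\end{equation}
In this step all edges are binary. A {\sl cut} is a finite set of edges which
meets every infinite path from $\varnothing$ exactly once. There are at most
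$4^p$ cuts with $p$ elements. Call $e$ {\sl rough} if
$\max(\|T_{e1}\|,\|T_{e2}\|)>\Lambda$, where now $\Lambda\ge1$ is chosen to
make this probability at most $1/32$. The subtrees over a cut are independent.
So the event $\Omega_0$ that no cut consists of rough edges has probability at
least $1-\sum_{p\ge1}8^{-p}>0$.

For a large integer $t$ put $n=\lfloor t^{1/3}\rfloor$ and
\[
r_i=(4\Lambda^2)^i2^{-t},\qquad a_i=4^{-ni}2^{-0.8t},\qquad 0\le i\le n .
\]
Let $F_i$ be the set of centres of closed balls of radius $r_i$ and
$\nu$-measure greater than $a_i$. Taking a maximal disjoint family of such
balls, we cover $F_i$ by at most $1/a_i$ balls of radius $2r_i$. Call an edge
$e$ of generation $i$ {\sl heavy} if $m_e\in F_i$. We have $r_n=2^{-t+o(t)}$
and $1/a_n=2^{0.8t+o(t)}$. So by \eqref{thin}, for large $t$ an edge of
generation $n$ is heavy with probability at most $1/32$.

Let $f$ be a successor of an edge $e$ of generation $i<n$. Condition on $T_f$,
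which is independent of $m_f$. If $\|T_f\|\le\Lambda$, then $T_f^{-1}F_i$ is
covered by at most $1/a_i$ sets of diameter at most $r_{i+1}$. Such a set has
measure at most $a_{i+1}$ unless it is contained in $F_{i+1}$. Hence
\[
\PP(e\text{ is heavy and not rough, }f\text{ is not heavy})
\le a_{i+1}/a_i=4^{-n}.
\]
Outside an event of probability $2^{1-n}$ this happens for no pair $e,f$.

Suppose that we are outside that event, that $\Omega_0$ occurs, and that
$\varnothing$ is heavy. Stop every path at its first rough edge, or at
generation $n$ if it has not been stopped before. We get a cut in which each
edge is rough, or is a heavy edge of generation $n$. On $\Omega_0$ this cut
reaches generation $n$, so it has more than $n$ elements. Thus
\[
\PP(\Omega_0,\ \varnothing\text{ is heavy})\le2^{1-n}+\sum_{p>n}4^p16^{-p}.
\]
The right-hand side is summable in $t$. By the Borel--Cantelli lemma, almost
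surely on $\Omega_0$ the ball of radius $2^{-t}$ about $m$ has measure at most
$2^{-0.8t}$ for all large $t$. Restricting $\nu$ to a set of positive measure
on which this holds uniformly, we obtain \eqref{frost}.

\vskip0.2cm
{\bf 4.} {\sl Fourier decay.} Let $\Phi(x)=M_\theta(x+h)$, where
$\sin\theta\ne0$ and $h\in\R$. Choose a compact interval $I$ with
$\nu_0(I)>0$, and a slightly larger compact interval $I'$, so that $I'+I'$
does not contain the pole of $\Phi$. By \eqref{pole}, $\Phi''$ does not vanish
on $I'+I'$. Take $\chi\in C_0^\infty(I')$ equal to $1$ on $I$, and for
$|\xi|\ge1$ put
\[
\varphi(x)=\chi(x)\int_Ie^{i\xi\Phi(x+v)}\,d\nu_0(v).
\]
The derivative in $x$ of $\Phi(x+v)-\Phi(x+v')$ is at least $c|v-v'|$ in
modulus, and its second derivative is $O(|v-v'|)$. Integration by parts and
\eqref{frost} give
\[
\int\bigl(|\varphi|^2+\xi^{-2}|\varphi'|^2\bigr)dx
\le C\iint\frac{d\nu_0(v)\,d\nu_0(v')}{1+|\xi||v-v'|}\le C|\xi|^{-0.8}.
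\]
On an interval of length $1/|\xi|$, the maximum of $|\varphi|^2$ is at most
$C|\xi|$ times the integral of $|\varphi|^2+\xi^{-2}|\varphi'|^2$ over that
interval. Using \eqref{frost} again, we get
$\int|\varphi|^2d\nu_0\le C|\xi|^{-0.6}$. So the image of $\nu*\nu$ under
$\Phi$ dominates a non-zero measure whose Fourier transform is
$O(|\xi|^{-0.3})$.

Conditionally on $l_j,B_j,m_{j3},\dots,m_{jB_j}$ for $j=1,2$, the variables
$m_1,m_2$ are independent and their distributions are images of this kind.
Since $|\xi|^{-0.6}$ is square integrable at infinity, the conditional
distribution of $m_1+m_2$ is not singular. Therefore $\nu*\nu$ is not
singular. By \eqref{rec}, $\nu$ is a mixture of M\"obius images of $\nu*\nu$.
So the mass $q$ of its singular part satisfies $q<1$ and $q\le q^2$. Hence
$q=0$. \qed

\subsection{Amplification along paths}
By \eqref{many}, the quantity in the next statement is an expected number of
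paths of length $n$.

\begin{prop}\label{amp}
There is $n$ such that $\mu^{*n}\{T:\|Tu\|<1/2\}>3$ for every unit vector $u$.
\end{prop}
{\bf Proof. 1.} {\sl The amplitude inequality.} For an edge $e$ of generation
$j$ put $A_e=\|T_{e_1}\cdots T_{e_j}u_{m_e}\|^{-1}$, and let
$A_\varnothing=1$. Define
\[
\kappa(x)=\Bigl(\frac{1+x^2}{1/4+x^2}\Bigr)^{1/2}>1 .
\]
Since $B_e\ge2$, the triangle inequality in $\R^2$ gives
$(1+s_e^2)^{1/2}\le\sum_j(1/4+m_{ej}^2)^{1/2}$. By \eqref{T} this means that
\begin{equation}\label{l1}
A_e\le\sum_{j=1}^{B_e}\frac{A_{ej}}{\kappa(m_{ej})}.
\end{equation}

\vskip0.2cm
{\bf 2.} We deduce that
\begin{equation}\label{growth}
\sup_j\int\|T\|^{-1}d\mu^{*j}(T)=\infty .
\end{equation}
Let $du$ be the rotation invariant probability measure on $\RP$. Let $F_R$ be
the set of $x$ where $|x|>R$ or $d\nu/du>R$. Its $du$-measure tends to $0$ as
$R\to\infty$. We claim that
\[
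\eps_R:=\sup_{x\in\RP}\mu^{*2}\{T:Tx\in F_R\}\to0 .
\]
Indeed, given $(l,B)$, the variable $h=m_2+\dots+m_B$ has a density. The
inequality $|M_{kl}(x+h)|>R'$ confines $x+h$ to an arc which shrinks to the
finite point $\cot kl$ as $R'\to\infty$. By dominated convergence,
$\sup_x\mu\{|Tx|>R'\}\to0$. For fixed $R'$, the existence of the density also
gives $\sup_{|x|\le R'}\mu\{Tx\in F_R\}\to0$ as $R\to\infty$. These two facts
prove the claim.

Call $e$ {\sl exceptional} if $m_e\in F_R$. Suppose that a path
$e_1,\dots,e_{2n}$ contains more than $n/2$ exceptional edges. Then more than
$n/4-1$ of them have indices of the same parity, not exceeding $2n-2$. Since
$m_{e_i}=T_{e_{i+1}}T_{e_{i+2}}m_{e_{i+2}}$, formula \eqref{many} bounds the
expected number of such paths by $(2K)^{2n}\eps_R^{\,n/4-1}$. Fix $R$ so that
this tends to $0$ as $n\to\infty$.

For large $n$, with probability at least $1/2$ there is no such path. Then we
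stop every path at its first non-exceptional edge of generation greater than
$n$. This edge has generation at most $2n$, and at least $n/2$ non-exceptional
edges precede it. On each of these $\kappa\ge\kappa(R)$. Iterating \eqref{l1},
we find that the sum of $A_e$ over the stopping edges is at least
$\kappa(R)^{n/2}$. Taking expectations, we obtain
\begin{align*}
\tfrac12\kappa(R)^{n/2}
&\le R\sum_{j=n+1}^{2n}\iint\|Tu\|^{-1}du\,d\mu^{*j}(T)\\
&\le C\sum_{j=n+1}^{2n}\int\frac{1+\log\|T\|}{\|T\|}\,d\mu^{*j}(T).
\end{align*}
The mass of $\mu^{*j}$ is at most $K^{2n}$, so the region $\|T\|>K^{4n}$
contributes $O(1)$ to each integral. Elsewhere $\log\|T\|=O(n)$. This proves
\eqref{growth}.

\vskip0.2cm
{\bf 3.} Let $O_n$ be the open set of matrices near which $\mu^{*n}$ dominates
a positive multiple of the Haar measure. Then $O_nO_{n'}\subset O_{n+n'}$. We
show that any compact subset of $\SL$ lies in some $O_n$.

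If $\sin\theta_i\ne0$, the analytic map
\[
(h_1,h_2,h_3)\mapsto
U(\theta_3)S(h_3)U(\theta_2)S(h_2)U(\theta_1)S(h_1)
\]
has rank 3 almost everywhere. Indeed, after translation its partial
derivatives are non-zero nilpotent matrices whose kernels are the lines
$h_2-\cot\theta_1$, $\infty$ and $\cot\theta_2$. Three nilpotent matrices with
distinct kernels are linearly independent. By Proposition \ref{ac}, $\mu^{*3}$
is therefore absolutely continuous. So $\mu^{*6}$ has a lower semicontinuous
density, and $O_6$ is dense in $\supp\mu^{*6}$.

By Lemma \ref{ell}, $O_6$ contains an elliptic matrix. Being open, it contains
a matrix of some finite order $q$. Then $O_{6q}$ is a neighbourhood of the
identity, and its powers increase to the whole connected group $\SL$.

\vskip0.2cm
{\bf 4.} Choose $n_0$ such that $\mu^{*n_0}$ dominates a positive multiple of
the Haar measure on $\{\|T'\|\le5\}$. For a unit vector $u$, consider the set
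$\{T':\|T'\|\le5,\ \|T'u\|\le1/4\}$. Its Haar measure is positive and
independent of $u$. It is invariant under rotations on the left, so on it the
direction of $T'u$ is uniformly distributed. For any $T\in\SL$, the unit
vectors $v$ with $\|Tv\|\le\sqrt2$ have measure at least $c/\|T\|$. Therefore
\[
\mu^{*(j+n_0)}\{T:\|Tu\|<1/2\}\ge c'\int\|T\|^{-1}d\mu^{*j}(T),
\]
where $c'>0$ does not depend on $u$ and $j$. It remains to use
\eqref{growth}. \qed

\subsection{Proof of Theorem \ref{key}}
Since $\nu(\{\infty\})=0$, we can pass to the limit in \eqref{rec}. So $\nu$
solves the recursion at $k$, on $\C_+\cup\R$. The value $m_e$ is real if and
only if all the $m_{ej}$ are real. Hence $q=\nu(\R)$ satisfies
$q=\E q^B\le q^2$, and $q$ is $0$ or $1$. Suppose that $q=1$. Then Proposition
\ref{amp} applies, and we fix its $n$.

For path data $\omega=((l_j,B_j,h_j))_{j=1}^n$ and a point $x$, put $x_n=x$,
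$x_{j-1}=M_{k'l_j}(x_j+h_j)$, and
\[
a(k',x,\omega)=\prod_{j=1}^n\frac{1+|x_j|^2}{1+|x_j+h_j|^2}.
\]
A factor with $x_j=\infty$ is understood as $1$. This function is jointly
continuous, with $x$ ranging over the Riemann sphere. For real data and $k'=k$
it equals $\|Tu_x\|^{-2}$, where $T$ is the product of the matrices along the
path. By \eqref{Y}, the Weyl functions at the point $k_i$ satisfy
\begin{equation}\label{path}
Y(m_\varnothing)\ge a(k_i,m_e,\omega_{e_1},\dots,\omega_{e_n})\,Y(m_e),
\qquad\gen(e)=n.
\end{equation}

Write $Q_i=Q_{\nu_{k_i}}^{\otimes n}$. These measures converge weakly to
$Q_\nu^{\otimes n}$. We claim that there are $D\ge2$ and $t_0>0$ such that,
for all large $i$ and all $x\in\C_+$ with $Y(x)\le t_0$,
\begin{equation}\label{unif}
Q_i\{\omega:\ a(k_i,x,\omega)>4,\ \max_jB_j\le D\}\ge3 .
\end{equation}
Otherwise \eqref{unif} would fail along a subsequence with $D_i\to\infty$ and
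$x_i\to x\in\RP$. By Proposition \ref{amp}, for some $D$ the set
$\{a(k,x,\cdot)>4,\ \max B_j\le D\}$ has $Q_\nu^{\otimes n}$-measure greater
than $3$. The conditions defining it are open in $(k',x,\omega)$, so weak
convergence gives a contradiction.

Put $p=D^{-2n}$. Since $\nu(\R)=1$, we can fix $i$ so large that \eqref{unif}
holds and $Y=Y(m_\varnothing(k_i))$ satisfies $\PP(Y>t_0)\le p/4$. As $Y>0$,
there is $t>0$ with
\[
\PP(Y>t)\le p\le\PP(Y\ge t).
\]
Then $\PP(t\le Y\le t_0)\ge3p/4$. Using independent auxiliary coins, we mark
some of the edges $e$ of generation $n$ which satisfy $t\le Y(m_e)\le t_0$.
This is done so that, given the branching numbers of the earlier generations,
the edges are marked independently with probability exactly $3p/4$.

Let $N$ be the number of marked edges $e$ whose path data belong to the set in
\eqref{unif} with $x=m_e$. By \eqref{many}, $\E N\ge9p/4$. At most $D^n$ edges
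satisfy the restriction on the branching numbers, so
$\E N(N-1)\le D^{2n}(3p/4)^2<p$. If $N\ge1$, then $Y>4t$ by \eqref{path}. Thus
\[
p\ge\PP(N\ge1)\ge\E N-\tfrac12\E N(N-1)>7p/4 .
\]
This contradiction shows that $q=0$. \qed

\subsection{Proof of Theorem \ref{all}}
An analytic function from $\C_+$ to $\C_+$ has finite non-tangential limits
almost everywhere. By Fubini's theorem, for almost every $k$ the limit in the
statement almost surely exists and is finite. The condition
$\PP(\sin kl=0)=0$ fails for at most countably many $k$. So the first
assertion follows from Theorem \ref{key}. Now take $y$ in the edge
$\varnothing$. By \eqref{green}, almost surely $\im G_y(k^2+i0)>0$ for almost
every $k\in\CA$. Since $\CA$ is open, $\Sigma\subset\sigma_{\rm ac}(-\Lap)$.

It remains to examine the complement of $\Sigma$. Put
$J=[-\infty,-b^{-1/2}]$. By \eqref{theta},
\begin{equation}\label{inv}
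M_\theta\bigl([-\infty,-b^{1/2}]\bigr)\subset J
\qquad\text{for }\theta\in[0,\theta_b]+\pi\Z .
\end{equation}
The value $-\infty$ is taken only if $\theta\in\pi\Z$ and the argument is
$-\infty$.

Let $k$ be an interior point of $\CG_+$. Then $kl_e\in(0,\theta_b)+\pi\Z$ for
all $e$. Cut off the tree after generation $n$ and impose the Dirichlet
condition at the new endpoints. Consider solutions of $-\psi''=k^2\psi$ on the
truncated subtree $\G_e$ which satisfy these conditions. Induction from the
endpoints, using \eqref{inv}, shows that such a solution is determined by its
value at the initial point of $e$, and that at this point $\psi'=kx\psi$ with
a finite $x\in J$. So $k^2$ is not an eigenvalue of the truncated operator.

The form domains of the truncated operators increase, and their union is dense
in $\mathsf H^{1,0}(\G)$. So their resolvents, extended by zero, converge
strongly to the resolvent of $-\Lap$. The interior of $\CG_+$ is an open set
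free of their spectra, and hence $k^2\notin\sigma(-\Lap)$. The interior of
$\CG_-$ is treated symmetrically.

Any other $k>0$ with $k^2\notin\Sigma$ belongs to $\CG_+\cap\CG_-$. Since
$\theta_b<\pi/2$, this means that $k\CL\subset\pi\Z$. For any such $k$ put
$\psi=c_e\sin kt$ on $e$, where $t$ is the distance from the initial point of
$e$, $c_\varnothing=1$ and $c_{ej}=B_e^{-1}c_e\cos kl_e$. All the vertex
conditions hold. If $\CL$ is bounded, this is an eigenfunction, because
$\sum_{\gen(e)=n}c_e^2\le2^{-n}$. In general, choose $L$ with
$K\PP(l\le L)>1$. Almost surely there are two successors of one edge from each
of which the edges of length at most $L$ form an infinite supercritical
Galton--Watson tree. Such a tree carries a unit flow to infinity of finite
energy \cite{Ly}. The difference of the two flows, with the signs adjusted as
above, supplies the coefficients $c_e$ of an eigenfunction.

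Finally, if $0\notin\Sigma$, then $\CL$ is bounded and all small $k$ are
interior to $\CG_+$. Since $0$ is not an eigenvalue, it is not in the
spectrum. \qed

\subsection{Proof of Theorem \ref{pure}}
Theorem \ref{all} gives $\sigma(-\Lap)=\Sigma$, and $0$ is not an eigenvalue.
Fix an edge $e$, and let $y$ divide it in a given rational ratio. We have to
show that almost surely $\rho_y$ has no singular part on $(0,\infty)$. Steps
1 -- 3 deal with $k\in\CA$, and Step 4 with $k\in\CG_\pm$.

\vskip0.2cm
{\bf 1.} Let $I$ be a compact interval in $\{k^2:k\in\CA\}$, and put
\[
\mathcal K=\{\sqrt{\lambda+i\eta}:\ \lambda\in I,\ 0<\eta\le1\}.
\]
The family $\{\nu_k\}_{k\in\mathcal K}$ is tight in $\C_+$. To see this, let
$k_i\in\mathcal K$, $k_i\to k$, and $\nu_{k_i}\to\nu$ on the sphere. We must
check that $\nu(\C_+)=1$. This is clear if $k\in\C_+$. Let $k$ be real. We may
assume that the distributions of $s_\varnothing(k_i)$ converge too. In the
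variable $w$, the measure $\nu$ is then the distribution of $e^{2ikl}w'$, with
$w'$ independent of $l$. Since $l$ has no atoms, the point $w=-1$ has mass
zero. Thus $\nu(\{\infty\})=0$, and Theorem \ref{key} applies.

\vskip0.2cm
{\bf 2.} We turn tightness into a bound for the weight $Z$; similar weights
were used in \cite{FHS}. Write $Z_f=Z(m_f(k))$ for $k\in\mathcal K$.

First, $\E Z_\varnothing<\infty$ for each fixed $k$. Indeed, choose $\delta$
with $K\PP(l<\delta)<1$. If $l_f\ge\delta$, then
$|w(m_f)|\le e^{-2\delta\im k}$, so $Z_f\le C(k)$. Iterate \eqref{Z}, stopping
at the first edges of length at least $\delta$. Their number has finite
expectation.

Given a compact set $\mathcal C\subset\C_+$ and $\delta'>0$, call an edge $ij$
of generation 2 {\sl good} if $h_i,h_{ij}\in\mathcal C$ and
$|\sin kl_i|\ge\delta'$, and {\sl bad} otherwise. The expected number of bad
edges is at most
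\[
2K\,\E[B;\ m_2+\dots+m_B\notin\mathcal C]+K^2\PP(|\sin(l\re k)|<\delta').
\]
By Step 1 and the absence of atoms, we can make this at most $1/2$ for all
$k\in\mathcal K$.

Suppose that $ij$ is good. Since $\im\cot kl_i\le0$, formula \eqref{pole}
shows that $m_i=M_{kl_i}(m_{ij}+h_{ij})$ is bounded by a constant, whatever
the value of $m_{ij}$. Then $s_\varnothing=m_i+h_i$ lies in a fixed compact
subset of $\C_+$, and $Z_\varnothing\le C$. If there is no good edge, we use
\eqref{Z} twice. In both cases
\begin{equation}\label{boot}
Z_\varnothing\le C+\sum_{f\text{ bad}}Z_f ,
\end{equation}
where $C$ does not depend on $k\in\mathcal K$. Badness depends only on the
path data. So \eqref{many} gives
$\E Z_\varnothing\le C+\frac12\E Z_\varnothing$, that is,
$\E Z_\varnothing\le2C$.

Let $N_r$ be the number of edges of generation at most $2r$. Iterating
\eqref{boot} $r$ times and using \eqref{many} again, we obtain
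\begin{equation}\label{ui}
Z_\varnothing(k)\le CN_r+Z^{(r)}(k),\qquad
Z^{(r)}\ge0,\qquad \E Z^{(r)}(k)\le2^{1-r}C .
\end{equation}
Note that $N_r$ does not depend on $k$.

\vskip0.2cm
{\bf 3.} Apply \eqref{ui} to the successors of $e$ and substitute into
\eqref{green}. For $\lambda\in I$ and $0<\eta\le1$ we get
\[
\im G_y(\lambda+i\eta)\le C_r+V_r(\lambda,\eta),\qquad
V_r\ge0,\qquad\E V_r\le C2^{-r},
\]
where the finite random variable $C_r$ does not depend on $\lambda$ and
$\eta$. The measures $\pi^{-1}\im G_y(\lambda+i\eta)\,d\lambda$ converge
vaguely to $\rho_y$. So for every open set $O\subset I$
\[
\pi\rho_y(O)\le C_r|O|+\liminf_{j\to\infty}\int_IV_r(\lambda,1/j)\,d\lambda .
\]
The singular part of $\rho_y$ in the interior of $I$ is carried by open sets
of arbitrarily small Lebesgue measure. By Fatou's lemma its expected mass is
at most $C2^{-r}$ for every $r$, so it vanishes almost surely. The interiors
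of countably many intervals $I$ cover $\{k^2:k\in\CA\}$.

\vskip0.2cm
{\bf 4.} Almost surely no two edges have commensurable lengths. We show that
then $G_y(k^2+i\eta)$ stays bounded as $\eta\downarrow0$, for every
$k\in\CG_+$. The case of $\CG_-$ is symmetric, so this will finish the proof.

Direct the edges $f\ne e$ away from $e$. In this orientation each of them
either ends at $o$ or has at least $b$ successors. We can choose numbers
$m_f\in J$ which satisfy \eqref{rec} in the new orientation, with
$s_f=-\infty$ if $f$ ends at $o$. Indeed, start from the values $-\infty$ at a
distance of $n$ edges from $e$, apply \eqref{inv}, and pass to a convergent
subsequence. The two ends of $e$ receive the corresponding sums
$s_\pm\in[-\infty,-b^{1/2}]$. Here $s_+$ belongs to the end farther from $o$,
and $s_-=-\infty$ if $e=\varnothing$.

These numbers define real solutions $\psi_\pm$ of $-\psi''=k^2\psi$. Each of
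them is non-trivial on $e$, has outward slope $\psi'/(k\psi)=s_\pm$ at the
corresponding end of $e$, and is continued beyond that end as follows. At a
vertex where $\psi\ne0$, put $\psi'=km_f\psi$ on each outgoing edge $f$. At a
vertex other than $o$ where $\psi=0$ and $\psi'\ne0$, continue $\psi$ into one
outgoing edge with $m_f=-\infty$, and by zero into the others. All the vertex
conditions are then satisfied.

For $p\ge b$ finite numbers $x_j\in J$ we have
$\sum(1+x_j^2)\le1+(\sum x_j)^2$. So at every vertex the sum of the outgoing
values of $\psi^2+k^{-2}\psi'^2$ is at most the incoming value.

The solutions $\psi_\pm$ are proportional on $e$ only if
$\theta+\arctan s_++\arctan s_-\in\pi\Z$, where $\theta\in[0,\theta_b]$
represents $kl_e$ modulo $\pi$. By \eqref{theta} this sum lies in
$[-\pi,-\pi/2]$. It equals $-\pi$ only if $\theta=0$ and $s_+=-\infty$. Then
$kl_e\in\pi\Z$ and $kl_f\in\pi\Z$ for some successor $f$ of $e$, which we have
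excluded.

So we can join multiples of $\psi_\pm$ at $y$ to a continuous function $\psi$
with $-\psi''-k^2\psi=\delta_y$. The sums of $\psi^2+\psi'^2$ over the spheres
about $y$ are uniformly bounded. For $0<\eta\le1$, the $\mathsf H^1$-norm of
$\psi$ on the ball of radius $2/\eta$ is therefore at most $C\eta^{-1/2}$.

Let $g=(-\Lap-k^2-i\eta)^{-1}\delta_y$ and $G=g(y)=G_y(k^2+i\eta)$. Then
$\eta\|g\|^2=\im G$ and $\|g'\|^2=\re G+k^2\|g\|^2$. Hence
$\|g\|_{\mathsf H^1}^2\le C|G|/\eta$. Let $\chi$ be the function of the
distance from $y$ which equals $1$ up to $1/\eta$, vanishes beyond $2/\eta$,
and is linear in between. Test the equation for $\psi$ with $\chi g$, test the
equation for $g$ with $\chi\psi$, and subtract. This gives
\[
G-\psi(y)=\int_\G\chi'(\psi'g-\psi g')+i\eta\int_\G\chi\psi g .
\]
Consequently $|G-\psi(y)|\le C|G|^{1/2}$, and $G$ is bounded. \qed

\section{Trees without boundary}
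Join at least $b+1$ independent copies of $\G$, finitely many, at their roots,
and impose the Kirchhoff conditions there. With $b+1$ copies and $B\equiv b$,
this is the Bethe lattice with independent edge lengths.

Theorems \ref{pure} and \ref{all} hold for this tree as stated. The Weyl
functions $m_e$ are the same as before, and \eqref{green} remains true. In
Subsection 6.5 the values of the truncated Weyl functions at $o$ have a common
sign, so the Kirchhoff condition forces $\psi(o)=0$. The eigenfunctions are
constructed from two flows, as there. In Step 4 of Subsection 6.6 the root is
treated like any other vertex.

Vertices of degree two do not affect the Laplacian. Since Theorem \ref{all}
allows atoms, it therefore has the following consequence for discrete trees.

\begin{cor}
Consider a Galton--Watson tree whose offspring number $\xi$ satisfies
$\xi\ge1$ and $1<\E\xi<\infty$. Let $b_0$ be the least value of $\xi$, and let
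$P$ be the transition operator of the simple random walk, acting in $\ell^2$
weighted by the degrees. Then almost surely
\[
\sigma_{\rm ac}(P)=\sigma(P)=[-r_0,r_0],\qquad r_0=\frac{2\sqrt{b_0}}{b_0+1}.
\]
\end{cor}
{\bf Proof.} Give each edge unit length, and suppress the non-root vertices
which have one child. We obtain $\xi$ copies of a tree $\G$ joined at $o$. For
this tree $l$ is geometric, $B$ is distributed as $\xi$ conditioned on
$\xi\ge2$, and they are independent. Let $\psi$ be the Weyl solution on each
copy, with $\psi(o)=1$, and let $m^{(1)},\dots,m^{(\xi)}$ be the corresponding
Weyl functions. On a unit edge
$\psi(1)=\psi(0)\cos k+k^{-1}\psi'(0)\sin k$. So the restriction of $\psi$ to
the vertices satisfies $P\psi=\psi\cos k$ away from $o$, and
\[
\bigl((P-\cos k)^{-1}\mathbf 1_o\bigr)(o)
=\frac{\xi}{(m^{(1)}+\dots+m^{(\xi)})\sin k}.
\]
By Theorem \ref{all} this function has non-real boundary values at almost
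every $k\in\CA\cap(0,\pi)$. The latter set is $(\theta_b,\pi-\theta_b)$ if
$b_0=b\ge2$, and it is $(0,\pi)$ if $b_0=1$. Thus
$[-r_0,r_0]\subset\sigma_{\rm ac}(P)$.

For a vertex $v$ and its child $v'$ we have
$2|f(v)f(v')|\le b_0^{-1/2}|f(v)|^2+b_0^{1/2}|f(v')|^2$. Summation over the
edges gives $\|P\|\le r_0$. \qed

\end{document}
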